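# Embedded Lagrangian mirrors of subvarieties of the algebraic torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact range of dimensions in which complete intersections in $(\mathbb C^\times)^n$ are always mirror to embedded exact Lagrangians with rank-one local systems. Every complete intersection of dimension $e\ge n/2$ has such a mirror. A very general one of dimension $0<e<n/2$ has none. A second obstruction applies to local systems of each finite rank, and shows that the curves with rank-one mirrors are exactly those lying in a translated 2-torus. We also determine which vertices of tropical curves have embedded exact Lagrangian lifts, and prove the minimality conjecture of Kuo and Williams.

## 1. Introduction

Let $T=\mathbb R^n/\mathbb Z^n$ and $G=(k^\times)^n$, with $k$ algebraically closed. Mirror symmetry assigns a complex of coherent sheaves on $G$ to each exact Lagrangian brane in $T^*T$. Every complex corresponds formally to an iterated cone of cotangent fibres. We ask which ones come from an actual embedded Lagrangian.

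Throughout, a **brane** is supported on a smooth, *embedded*, exact, eventually conical Lagrangian $L\subset T^*T$. It may be disconnected, and its Legendrian boundary is arbitrary. Its **mirror** is defined by sheaf quantization, as in Kuo–Williams [KW]; see §2.

### Previous results

Embedded exact mirrors were known in codimension one, and hence for products of such examples.

* For $n=2$ they come from dimer models [STWZ, TWZ]. Lifts of tropical hypersurfaces were built by Matessi [Ma] and Hicks [Hi1].
* Kuo and Williams [KW, §5] realize every two-term complex whose bipartite graph embeds in $T$. They pose the realization problem for longer resolutions, and have no construction even in codimension two [KW, §1.3].
* Mikhalkin's embedded lifts of trivalent tropical curves [Mi] are generally not exact. Hicks [Hi2] showed that the lift of a generic tropical line in $\mathbb R^3$ bounds a holomorphic disc.
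* Haney [Ha] built a singular lift of the four-valent vertex, and an immersed exact Lagrangian whose mirror is supported on a line in 3-space.
* Sheridan and Smith [SS, Remark 4.15] ask which tropical 1-cycles have graded, locally exact, embedded lifts.

I know of no earlier theorem showing that a given subvariety has no embedded exact mirror.

### New results

Call a complete intersection *very general* if it is cut out in $G$ by polynomials of any given degrees whose coefficients are algebraically independent over $\mathbb Q$.

**Theorem A (the threshold).** *Let $k=\mathbb C$ and $0<e<n$.*

1. *If $2e\ge n$, the structure sheaf of every $e$-dimensional complete intersection in $G$ is the mirror of a rank-one brane. Hence every irreducible $e$-dimensional subvariety is a component of the support of such a mirror.*
2. *If $2e<n$, a very general $e$-dimensional complete intersection is not a component of the support of the mirror of any rank-one brane.*

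There are two obstructions. Let $S\subset G$ be the support of the mirror of a brane on $L$. Products of subvarieties refer to the group law of $G$.

**Theorem B (geometric obstruction).** *Suppose the brane has rank at most $r$. For any positive-dimensional irreducible components $V_0,\dots,V_{r+1}$ of $S$, repetitions allowed,*
$$\dim (V_0V_1\cdots V_{r+1})<\dim V_0+\dots+\dim V_{r+1}.$$

**Corollary.** *A curve that is a component of $S$ lies in a translated subtorus of dimension at most $r+1$. The structure sheaf of an irreducible curve is the mirror of a rank-one brane if and only if the curve lies in a translated subtorus of dimension at most two.*

In particular, the two space curves that serve as the first examples of [KW, §1.7] have no embedded rank-one mirror.

**Theorem C (arithmetic obstruction).** *Suppose the brane has rank one. Let $V_1,V_2$ be irreducible components of $S$, and let $D$ be the closure of $V_1V_2^{-1}$. If $\dim D=\dim V_1+\dim V_2$, then $D$ is an irreducible component of one of the jump loci*
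$$J_m=\{g\in G:\dim H^*(L;k_g)\ge m\},$$
*where $k_g$ is the rank-one local system given by $g$. In particular, $D$ is defined over the algebraic closure of the prime field.*

The next statement concerns only symplectic topology. An *exact lift* of a weighted fan is a graded, embedded, exact Lagrangian asymptotic to it; §7 gives the precise definition.

**Theorem D (tropical lifts).**

1. *A tropical fan having three maximal cones with linearly independent spans has no exact lift.*
2. *A one-dimensional tropical fan has an exact lift if and only if it lies in a plane and all its weights have the same sign.*

Part 2 answers the local, single-vertex form of the Sheridan–Smith question. Part 1 excludes the standard tropical $e$-plane in $\mathbb R^n$ whenever $0<3e\le n$. Finally, §8 proves [KW, Conjecture 1.1].

The obstructions compare the endomorphisms of a brane with $H^*(L)$, an idea used for compact Lagrangians in [Se, AS]. The new step is to use all twists by local systems on $T$ at once, together with the polynomial identities satisfied by cup products.

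Two questions remain open here. I do not know whether every subvariety over $\overline{\mathbb Q}$ with $n/3<e<n/2$ occurs in rank one, or whether every subvariety occurs when the rank is unbounded.

## 2. Setting and quoted results

All functors are derived, and "sheaf" means a complex of sheaves of $k$-vector spaces. Put $R=k[\mathbb Z^n]$, so that $G=\operatorname{Spec}R$, and let $\pi:\mathbb R^n\to T$ be the projection. For a sheaf $\mathcal F$ on $T$ set
$$W\mathcal F=\Gamma_c(\mathbb R^n;\pi^*\mathcal F)[n]\in D(R).$$
This is the mirror functor of [KW], up to normalization. It identifies locally constant sheaves with $D(R)$, and it is left adjoint to their inclusion into all sheaves.

The undecorated $\otimes$ is the tensor product of sheaves. On $D(R)$ it is the external product followed by pushforward along the multiplication $G\times G\to G$. The residue field at $g\in G$ is the rank-one local system $k_g$.

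Call $P\in D(R)$ **finite** if its total cohomology is finite-dimensional. For finite $P$,
$$\operatorname{Hom}^*(\mathcal F,P)=\operatorname{Hom}_R^*(W\mathcal F,P),\qquad \operatorname{Hom}^*(P,\mathcal F)=\operatorname{Hom}_R^*(P,W\mathcal F).\tag{2.1}$$
The first equality is the adjunction. The second follows from it, because Verdier duality on $T$ gives $\operatorname{RHom}(P,\mathcal F)^\vee=\operatorname{RHom}(\mathcal F,P[n])$. Since $P$ is dualizable, we also have $W(\mathcal F\otimes P)=W\mathcal F\otimes P$.

If $f:X\to T$ is a map and $\mathcal G$ has compact support, then $Wf_*\mathcal G$ is computed on the induced $\mathbb Z^n$-cover of $X$. So it depends only on the homotopy class of $f$. The Künneth formula gives, up to a shift,
$$W(f_1+f_2)_*(\mathcal G_1\boxtimes\mathcal G_2)\cong Wf_{1*}\mathcal G_1\otimes_RWf_{2*}\mathcal G_2.\tag{2.2}$$

We quote three groups of results. A sheaf is *simple* along a smooth conic Lagrangian if it has microlocal rank one there.

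**(Q) Quantization** ([JT], after [NZ]; see [KW, §2.4]). The Lagrangian $L$ carries a locally constant sheaf of categories with fibre $D(k)$. A brane $E$ is a global object of it. It has rank $r$ if it is locally $k^r$ in a single degree.

There is a fully faithful functor $Q$ from branes to sheaves on $T$ whose singular support at infinity lies in $\partial_\infty L$. To define it, perturb $L$ at infinity so that the height $t$ on its Legendrian lift is proper and bounded below. Take the sheaf on $T\times\mathbb R$ that vanishes for $t\ll0$, has singular support on this lift, and microlocalizes to $E$. Then push forward to $T$.

A rank-one brane exists if the Maslov class vanishes and $w_2(L)$ dies in $H^2(L;k^\times)$ [G, Part 10]. Its quantization is simple along $\partial_\infty L$, with degree given by the grading.

**(GKS) Isotopies** [GKS]. A compactly supported contact isotopy of a cosphere bundle acts on sheaves. It moves their singular supports and preserves simplicity.

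The sheaf describing such an isotopy is non-characteristic for projection to the time interval. Cohomology with coefficients in any local system is therefore unchanged, for compactly supported sheaves. In particular, isotopies over $T$ or $T\times\mathbb R$ preserve the mirror.

**(KS) Operations** [KS, §§5.4, 7.5]. We use the standard bounds on singular supports. Simplicity is preserved by external products, Verdier duality and transversal non-characteristic pullback. It is preserved by proper pushforward when the Lagrangian reduces transversally and injectively.

We write $\mathcal F=Q(E)$, $M=W\mathcal F$ and $S=\operatorname{supp}M$. As in [KW], we take $\mathcal F$ to be constructible, so $M$ is perfect. For a smooth $L$ this is arranged by a small isotopy, which can be fixed on given compact pieces where $\partial_\infty L$ is already linear.

Each step in the definition of $Q$ commutes with tensoring by a finite local system. Let $\mathcal A=\mathcal End(E)$, a local system of matrix algebras on $L$. Full faithfulness then gives
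$$\operatorname{Hom}^*(\mathcal F,\mathcal F\otimes P)=H^*(L;\mathcal A\otimes P)\qquad(P\text{ finite}),\tag{2.3}$$
with composition corresponding to cup product. Theorems B and C use nothing else about $Q$.

We also need an elementary fact. For a point $a$ of an algebraic torus with coordinate ring $\mathcal O$, let $\kappa_a^\ell$ be the Koszul complex on the functions $(z_j-a_j)^\ell$. It receives a map $\mathcal O\to\kappa_a^\ell$.

**(K)** If $N$ is finite and supported at $a$, then for large $\ell$ the map $N\to N\otimes_{\mathcal O}\kappa_a^\ell$ is split injective, and $\operatorname{RHom}_{\mathcal O}(\kappa_a^\ell,N)\to N$ is split surjective.

Indeed, for large $\ell$ these functions act by zero on $N$ in the derived category.

## 3. Proof of Theorem B

**Lemma 3.1.** *Let the brane have rank at most $r$, where $r\ge1$, and let $a_0,\dots,a_{r+1}\in G$ be distinct. For each $i$, let $\omega_i:K_i'\to M\to K_i$ be a composite in which $K_i'$ and $K_i$ are finite and supported at $a_i$. Then $\omega_0\otimes\dots\otimes\omega_{r+1}=0$.*

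*Proof.* Call a map $X\to Y\otimes P$, with $P$ finite, a map $X\to Y$ *with coefficients*. Such maps compose associatively, with coefficients multiplying. We identify reorderings of coefficients by the symmetry of $\otimes$.

By (2.1), the two factors of $\omega_i$ lift to maps $K_i'\to\mathcal F\to K_i$. Regard these as maps with coefficients
$$\beta_i:k_T\to\mathcal F,\qquad \alpha_i:\mathcal F\to k_T.$$
Then $\alpha_i\beta_i=\omega_i$. For $i\ne j$ we have $\alpha_i\beta_j\in\operatorname{Hom}_R(K_j',K_i)=0$, since the supports are disjoint.

Put $x_i=\beta_i\alpha_{i+1}$ for $0\le i\le r$. These are endomorphisms of $\mathcal F$ with coefficients. For any word $w$ in $x_1,\dots,x_r$, possibly empty, the relations above give
$$x_0\,w\,\beta_{r+1}=0\quad\text{unless } w=x_1x_2\cdots x_r.\tag{3.1}$$

Matrices of size at most $r$ satisfy the multilinear Cayley–Hamilton identity [P]:
$$\sum_{\sigma\in \mathfrak S_{r+1}}\operatorname{sgn}(\sigma)\,c_\sigma\, w_\sigma=0.$$
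Here $w_\sigma$ is the word in $X_1,\dots,X_r$ read along the cycle of $\sigma$ through $r+1$. The scalar $c_\sigma$ is the product of the traces of the words read along the other cycles. The word $X_1\cdots X_r$ occurs exactly once, with $c_\sigma=1$. The identity holds over any commutative ring.

It is thus an identity between maps of local systems $\mathcal A^{\otimes r}\to\mathcal A$. By (2.3) we may evaluate it on $x_1,\dots,x_r$. Each $c_\sigma$ becomes a scalar-valued cohomology class of $L$ with coefficients, so it commutes with $x_0$.

Multiply on the left by $\alpha_0x_0$ and on the right by $\beta_{r+1}$. By (3.1) a single term survives, and
$$0=\alpha_0x_0x_1\cdots x_r\beta_{r+1}=\omega_0\omega_1\cdots\omega_{r+1}.$$
This composite with coefficients is $\omega_0\otimes\dots\otimes\omega_{r+1}$. ∎

**Lemma 3.2.** *Let $M$ be any perfect complex with support $S$. Suppose $\mathbf a=(a_1,\dots,a_m)$ is an isolated point of a fibre of the multiplication map $S^m\to G$. Then there are composites $\omega_i$ as in Lemma 3.1 with $\omega_1\otimes\dots\otimes\omega_m\neq0$.*

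*Proof.* Take $\omega_i$ to be
$$\operatorname{RHom}_R(k_{a_i},M)\to M\to M\otimes_R\kappa_{a_i}^\ell.$$
Let $\mathcal O$ be the coordinate ring of $G^m$ and put $N=M^{\boxtimes m}$. Then $\bigotimes\omega_i$ is the pushforward, under multiplication $\mu:G^m\to G$, of
$$\operatorname{RHom}_{\mathcal O}(k_{\mathbf a},N)\to N\to N\otimes_{\mathcal O}\kappa_{\mathbf a}^\ell .$$

Put $g=\mu(\mathbf a)$ and $H=\mu^{-1}(g)$. Apply the functor $\operatorname{RHom}_R(k_g,\mu_*-)=\operatorname{RHom}_{\mathcal O}(\mathcal O_H,-)$. The complex $\operatorname{RHom}_{\mathcal O}(\mathcal O_H,N)$ has support $S^m\cap H$, so it has a nonzero finite summand $N_0$ at $\mathbf a$. Our composite becomes
$$\operatorname{RHom}_{\mathcal O}(k_{\mathbf a},N_0)\to N_0\to N_0\otimes_{\mathcal O}\kappa_{\mathbf a}^\ell .$$
In the lowest cohomological degree of $N_0$, the first map is the inclusion of the socle, which is nonzero. The second map is split injective for large $\ell$, by (K). So the composite is nonzero. ∎

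If equality held in Theorem B, a general point of $V_0\times\dots\times V_{r+1}$ would have distinct coordinates and be isolated in its fibre in $S^{r+2}$. The two lemmas would then contradict each other. This proves Theorem B. ∎

## 4. Proof of Theorem C

The complex $\operatorname{RHom}_R(M,M\otimes k_g)$ has support $S\cap gS$. At an isolated point $a$ of this set it has a nonzero finite summand, which we call $N_{a,g}$.

**Lemma 4.1.** *Every class in $H^*(N_{a,g})$ equals $W(u)$ for some $u\in\operatorname{Hom}^*(\mathcal F,\mathcal F\otimes k_g)$.*

*Proof.* By (K), the class factors through $M\to M\otimes_R\kappa_a^\ell$ for large $\ell$. This complex is finite, so both factors lift by (2.1). ∎

Now let the brane have rank one. Regard $R$ as a local system on $T$, and let $R$ act through that factor on both sides of the map
$$A:=\operatorname{RHom}(\mathcal F,\mathcal F\otimes R)\longrightarrow \operatorname{RHom}(\mathcal F,M\otimes R)=\operatorname{RHom}_R(M,M\otimes R)=:\mathcal E .$$
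Computing with a finite triangulation shows that $A$ is perfect. By (2.3), its fibre at $g$ has cohomology $H^*(L;k_g)$.

The complex $\mathcal E$ is the pushforward of $M^\vee\boxtimes M$ under $(a,b)\mapsto a/b$. By hypothesis, $V_1\times V_2\to D$ is generically finite. So there is an open set $U\subset G$, meeting $D$, over which $V_1\times V_2$ is finite and disjoint from the other components of $S\times S$.

Over $U$ this gives a direct summand $\mathcal E'$ of $\mathcal E$ that is perfect with support $D\cap U$. Its fibre at $g$ is a sum of complexes $N_{a,g}$. By Lemma 4.1, $A\to\mathcal E'$ is surjective on the cohomology of every such fibre.

Choose $g\in D\cap U$ at which $m=\dim H^*(L;k_g)$ is minimal. Then $D\subset J_m$. Represent $A$ and $\mathcal E'$ by minimal free complexes over the local ring at $g$. By Nakayama's lemma, the map between them is surjective in each degree.

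Near $g$, the locus $J_m$ is the zero set of the differential of $A$. By surjectivity, the differential of $\mathcal E'$ also vanishes there. Since $\mathcal E'$ has a nonzero term, $J_m\subset\operatorname{supp}\mathcal E'=D$ near $g$. Hence $D$ is a component of $J_m$.

Finally, $L$ is homotopy equivalent to a finite cell complex. So $J_m$ is defined by rank conditions on matrices over $\mathbb Z[\mathbb Z^n]$. ∎

## 5. Construction of embedded mirrors

**Theorem 5.1.** *Let $1\le d\le n/2$, and let $F_1,\dots,F_d$ be two-term complexes of finitely generated free $R$-modules. Then $F_1\otimes_R\dots\otimes_RF_d$ is the mirror of a rank-one brane.*

We map a product of $d$ bipartite graphs into $T$ and smooth its conormal Lagrangian. When $2d=n$ we also have to remove double points. We ignore overall shifts, which can be absorbed into the brane.

### 5.1 Models

Let $N$ be a manifold, $p:N\times\mathbb R\to N$ the projection, and $\lambda=\xi\,dx$ the Liouville form. Use coordinates $(x,t;\xi,\tau)$ on $T^*(N\times\mathbb R)$.

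A **model** on $N$ is a sheaf $\mathcal K$ on $N\times\mathbb R$, with support proper over $N$, such that:

* $SS(\mathcal K)\cap\{\tau=1\}$ is the graph of a smooth function $t=h$ over a properly embedded Lagrangian $L\subset T^*N$, with $dh=-\lambda|_L$;
* $\mathcal K$ is simple along this set.

No condition is imposed where $\tau\le0$, and $L$ need not be conical at infinity.

A model is **tame** for a Riemannian metric if $h$ has a smooth extension $\tilde h$ to $T^*N$ for which $\tilde h$ and $\{|\xi|^2,\tilde h\}/(1+|\xi|)$ are bounded over compact subsets of $N$. Being a model is a local condition on $N$. So is tameness, by a partition of unity.

Given models $\mathcal K_1,\mathcal K_2$, push $\mathcal K_1\boxtimes\mathcal K_2$ forward along $(t_1,t_2)\mapsto t_1+t_2$. By (KS), this **product** is a model with Lagrangian $L_1\times L_2$ and height $h_1+h_2$. Its image under $p_*$ is $p_*\mathcal K_1\boxtimes p_*\mathcal K_2$. If the factors are tame, it is tame for the product metric.

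Call a sheaf $\mathcal G$ on $N$ **elementary** if there are finitely many disjoint closed compact submanifolds $C$, with tubular neighbourhoods $C\times\mathbb R^m$, such that:

* away from them, $\mathcal G$ is locally a shift of the constant sheaf on a submanifold;
* on $C\times\mathbb R^m$, it is a shift of $k_{C\times\operatorname{cone}(B)}$ or of its Verdier dual.

Here $B\subset S^{m-1}$ is a closed submanifold of positive codimension. It may be empty or have components of different dimensions.

**Lemma 5.2.** *For an elementary sheaf $\mathcal G$ there is a model $\mathcal K$, tame for every metric, that equals $\mathcal G\boxtimes k_0$ outside an arbitrarily small neighbourhood of the submanifolds $C$. Moreover $c_*p_*\mathcal K\cong\mathcal G$ for a map $c:N\to N$ that is homotopic to the identity by a homotopy supported in that neighbourhood.*

*Proof.* Away from the $C$'s, $\mathcal G\boxtimes k_0$ is already a model, with $L$ a conormal bundle and $h=0$. Consider next $\mathcal G=k_{C\times\operatorname{cone}(B)}$.

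Choose a smooth $\delta:S^{m-1}\to[0,1]$ that vanishes exactly on $B$ and is the squared distance to $B$ nearby. Choose a smooth $w\ge0$ with $w(1)>1$, with $w'<0$ on $(-\infty,2)$, and with $w=0$ on $[2,\infty)$. In polar coordinates put
$$\phi(\rho\theta)=w(\rho)^2-\delta(\theta)\qquad(\rho\ge1),$$
and extend $\phi$ smoothly and positively over the unit ball. Let $\mathcal K$ be the constant sheaf on $C\times\{t^2\le\phi\}$. For $\rho>2$ it equals $\mathcal G\boxtimes k_0$.

Over $\rho<2$, the set $\{t^2\le\phi\}$ is a smooth domain. There $h=-\sqrt\phi$, and $L$ is the graph of $d\sqrt\phi$ over $\{\phi>0\}$. Near $\phi=0$ we have $h=-\tfrac12|d\phi|\,\tau/|\xi|$.

Near a point of the support with $\rho\ge2$, Fermi coordinates give $\phi=w(u)^2-|v|^2$, with $v$ normal to the cone. Consider the (GKS) family obtained by applying the time-$s$ geodesic flow to the skyscraper at $(v,t)=0$. Over $s\ge0$ it is the constant sheaf on $\{|(v,t)|\le s\}$. Our $\mathcal K$ is its pullback under $s=w(u)$, which is non-characteristic and transversal.

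So $\mathcal K$ is simple. With $\mu,\eta$ dual to $u,v$, its singular support off the zero section is
$$(v,t)=-w(u)\frac{(\eta,\tau)}{|(\eta,\tau)|},\qquad \mu=|(\eta,\tau)|\,dw(u).$$
At $\tau=1$ the resulting Lagrangian is a graph over the coordinates $(u,\eta)$, so it is properly embedded.

In both charts, the closure of $L$ in the radial compactification $\{[\xi:\tau]:\tau\ge0\}$ is a smooth submanifold with boundary, and $h$ is smooth on it. Thus $h$ extends smoothly to the compactification. The geodesic vector field of any metric also extends smoothly at infinity, which gives tameness.

We have $p_*\mathcal K=k_{C\times\{\phi\ge0\}}$. Let $c$ be a radial map that collapses $\{\rho\le2\}$ to the origin, is injective elsewhere, and is the identity for $\rho\ge3$. The set $\{\phi\ge0,\ \rho\le2\}$ is star-shaped, so $c_*p_*\mathcal K=\mathcal G$.

For the Verdier dual of $\mathcal G$, dualize $\mathcal K$ and reflect $t$. This replaces $(L,h)$ by $(-L,-h)$, and duality commutes with $c_*p_*$. Rescaling $\mathbb R^m$ makes the neighbourhood as small as we like. ∎

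### 5.2 Removing a double point

In $\mathbb R^{2d}=\mathbb R^d_x\times\mathbb R^d_y$, let $\Pi_1=\{y=0\}$ and $\Pi_2=\{x=0\}$. Their conormal bundles intersect.

**Lemma 5.3.** *There is an elementary sheaf $\mathcal H$ on $\mathbb R^{2d}$ that equals $k_{\Pi_1}\oplus k_{\Pi_2}$ outside a ball. For a radial map $c$ collapsing a larger ball to the origin, this identification extends to an isomorphism $c_*\mathcal H\cong k_{\Pi_1}\oplus k_{\Pi_2}$.*

*Proof.* Let $Z=\{|x|=|y|=2\}\cong S^{d-1}\times S^{d-1}$, and set
$$\begin{aligned}Y_1&=\{|x|\ge2,\ y=0\}\cup\{|x|=2,\ |y|\le2\},\\ Y_2&=\{x=0,\ |y|\ge2\}\cup\{|x|\le2,\ |y|=2\},\\ Y_0&=\{|x|=|y|\le2\}\smallsetminus\Delta .\end{aligned}$$
Here $\Delta$ is a small open $(2d-1)$-ball in the cone, away from $0$ and $Z$. The three sets meet pairwise exactly in $Z$. Define
$$\mathcal H=\ker\big(k_{Y_0}\oplus k_{Y_1}\oplus k_{Y_2}\to k_Z\big),$$
using the sum of the restriction maps.

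Near $Z$, this is a shift of the Verdier dual of the constant sheaf on $Z\times(\text{tripod})$. The other singular loci are the origin, $\partial\Delta$, and the two spheres of radius $2$ in $\Pi_1$ and $\Pi_2$. Near each of these, $\mathcal H$ has the form $k_{C\times\operatorname{cone}(B)}$. So $\mathcal H$ is elementary.

The cohomology $H^*(Z)$ has basis $1,a,b,ab$, where $a$ and $b$ are the classes of a point in the two spheres. Restriction identifies $H^*(Y_1)$ with $\langle1,a\rangle$ and $H^*(Y_2)$ with $\langle1,b\rangle$. Since $Y_0\cup\Delta$ is contractible, Mayer–Vietoris identifies $H^*(Y_0)$ with $\langle1,ab\rangle$. These statements also hold for $d=1$, where $Z$ is four points and $\Delta$ cuts one of them off from the rest.

Therefore $\bigoplus_iH^*(Y_i)\to H^*(Z)$ is onto. Its kernel is $k^2$ in degree zero, with coordinates the constants on $Y_1$ and $Y_2$. This kernel is the stalk of $c_*\mathcal H$ at the origin, and its two coordinates restrict to the constants on $\Pi_1\smallsetminus0$ and $\Pi_2\smallsetminus0$. Hence $c_*\mathcal H\cong k_{\Pi_1}\oplus k_{\Pi_2}$. ∎

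### 5.3 Making the end conical

The next lemma is a sheaf-theoretic version of the cylindrization of product Lagrangians in [GPS].

**Lemma 5.4.** *If $\mathcal K$ is a model on $T$ that is tame for some metric, then $Wp_*\mathcal K$ is the mirror of a rank-one brane.*

*Proof.* Steps 1–3 apply contact isotopies of $S^*(T\times\mathbb R)$, cut off at large $|t|$. By (GKS) they preserve $Wp_*\mathcal K$. Compactly supported Hamiltonian isotopies of $T^*T$ lift to such isotopies.

*Step 1: a Legendrian slice.* Let $\gamma$ be the unit-speed geodesic vector field. By tameness, we can choose a large regular value $\varrho$ of $|\xi|$ on $L$ such that $|\gamma\tilde h|<\varrho$ on $\mathbb S=\{|\xi|=\varrho\}$.

The forms $\lambda_s=(\lambda+s\,d\tilde h)|_{\mathbb S}$ then satisfy $\lambda_s(\gamma)>0$ for $0\le s\le1$. Let $\psi_s$ be the flow of $\mathsf v_s=-\tilde h\gamma/\lambda_s(\gamma)$. Since $\gamma$ spans the kernel of $d\lambda_s$, Cartan's formula gives $\psi_s^*\lambda_s=\lambda_0$. As $\lambda_1$ vanishes on $L\cap\mathbb S$, the submanifold $\Lambda=\psi_1^{-1}(L\cap\mathbb S)$ is Legendrian.

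Each $\mathsf v_s$ is a multiple of $\gamma$. So $\psi_s$ extends to the flow of a compactly supported Hamiltonian that vanishes on $\mathbb S$. Over $\mathbb S$, the lifted flow satisfies
$$\dot t=-\lambda(\mathsf v_s)=\frac{d}{ds}\big(s\,\tilde h\circ\psi_s\big).$$
After applying its inverse, $L$ meets $\mathbb S$ transversally in $\Lambda$, and $h=0$ on $\Lambda$.

*Step 2: a conical shell.* By the Legendrian neighbourhood theorem, $T^*T$ is symplectomorphic near $\Lambda$ to $T^*(\Lambda\times\mathbb R_{>0})$. The cone over $\Lambda$ is the zero section, and $|\xi|$ is the coordinate on $\mathbb R_{>0}$.

By transversality, $L$ is there the graph of $df$, where $f$ and $df$ vanish along $\Lambda$. Cutting $f$ off near $\Lambda$ is a compactly supported Hamiltonian isotopy, which stays in the neighbourhood because $f$ vanishes to second order. Afterwards $L$ is conical, with $h=0$, on a shell $\varrho-2\epsilon\le|\xi|\le\varrho$.

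*Step 3: removing the outer part.* Put $\nu=\tau/|\xi|$. Choose $\chi\ge0$ with compact support in $(-1,1/(\varrho-\epsilon))$ and positive on $[0,1/\varrho]$. The homogeneous Hamiltonian $t\,|\xi|\,\chi(\nu)$ has a complete flow with $\dot\nu=-\chi(\nu)$. This flow preserves $\{t=0\}$, and there it changes only $\tau$.

Run it until the level $\nu=1/\varrho$ reaches $\nu=0$. Everything beyond the shell moves into $\tau\le0$. The shell stretches out to infinity, and the interior stays fixed. The result is a model $\mathcal K_1$ with embedded, eventually conical Lagrangian
$$L_1=(L\cap\{|\xi|\le\varrho\})\cup[1,\infty)\cdot\Lambda .$$

*Step 4: comparison with (Q).* Use the flat metric. Let $\varphi(y)=-\epsilon\log(\epsilon^2-|y|^2)$ on $\{|y|<\epsilon\}$, and let $\mathcal J$ be the constant sheaf on $\{t\ge\varphi(y)\}\subset\mathbb R^n\times\mathbb R$. Form the convolution $\mathcal K_2=\mathcal K_1*\mathcal J$, which is a proper pushforward.

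Every nonzero covector in $SS(\mathcal J)$ has $\tau>0$. By (KS), $\mathcal K_2$ is therefore simple, and its entire singular support at infinity is the image of the lift of $L_1$ under
$$(x,t,\xi)\mapsto(x+y,\ t+\varphi(y),\ \xi),\qquad\text{where } d\varphi(y)=-\xi .$$
On this Legendrian, $t$ is proper and bounded below. Also, $\mathcal K_2$ vanishes for $t\ll0$.

Up to sign, the underlying symplectomorphism is generated by a function of $\xi$ of the form $\epsilon|\xi|-\epsilon\log|\xi|+O(1)$. So $\mathcal K_2$ is the sheaf used in (Q) for a rank-one brane on the $\epsilon$-geodesic pushoff of $L_1$. Finally, $p_*\mathcal K_2$ is the convolution of $p_*\mathcal K_1$ with the constant sheaf on a closed ball. By (2.2) it has the same mirror. ∎

### 5.4 Proof of Theorem 5.1

As in [KW], encode the matrix of $F_i$ by a bipartite graph $\Theta_i$. It has a black vertex for each column, a white vertex for each row, and an edge for each nonzero monomial $cz^m$ in an entry. Let $f_i:\Theta_i\to T$ send all vertices to $0$ and each such edge to a loop of class $m$. Put
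$$\mathcal G_i=\operatorname{fib}\Big(\bigoplus_{b\text{ black}}k_{\operatorname{star}(b)}\to\bigoplus_{w\text{ white}}k_w\Big).$$
Here $\operatorname{star}(b)$ is the abstract tree formed by the edges at $b$, and its constant sheaf is pushed forward to $\Theta_i$. The map is evaluation at the leaves, weighted by the coefficients $c$. Computing on the $\mathbb Z^n$-cover gives $Wf_{i*}\mathcal G_i\cong F_i$.

Thicken $\Theta_i$ to an open oriented surface $N_i$. Near a black vertex, $\mathcal G_i$ is the constant sheaf on a star. Near a white vertex it is a shift of the dual of such a sheaf. So $\mathcal G_i$ is elementary.

Let
$$N=N_1\times\dots\times N_d\times\mathbb R^{n-2d}\ \supset\ X=\Theta_1\times\dots\times\Theta_d\times0,$$
and let $\mathcal G$ be the external product of the $\mathcal G_i$ and $k_0$. The $n$-manifold $N$ is open and parallelizable. By Hirsch's theorem [Hir], $f_1+\dots+f_d$ is therefore homotopic to an immersion $\iota:N\to T$. By (2.2),
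$$W\iota_*\mathcal G\cong F_1\otimes_R\dots\otimes_RF_d.$$

Perturb $\iota$ into general position on $X$. If $2d<n$, it embeds $X$. If $2d=n$, it embeds $X$ apart from finitely many transverse double points between open $d$-cells.

Choose disjoint coordinate balls $U_j$ around the double points, with closures missing the image of the $(d-1)$-skeleton. We can arrange that $\iota_*\mathcal G\cong k_{\Pi_1}\oplus k_{\Pi_2}$ on each. Delete from $X$ the preimages of smaller open balls, leaving a compact set $X_0$. Then $\iota$ embeds a neighbourhood $N_0$ of $X_0$. After shrinking $N_0$, choose a metric on $T$ that pulls back to a product metric on $N_0$.

Apply Lemma 5.2 to each $\mathcal G_i$ and form the product model. With small enough choices, it differs from $\mathcal G\boxtimes k_0$ only near the $(d-1)$-skeleton, inside $N_0$ and away from the sets $\iota^{-1}(U_j)$. Its pushforward to $T\times\mathbb R$ is then a tame model except at the double points.

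Over each $U_j$, replace it by the model that Lemma 5.2 assigns to the sheaf $\mathcal H$ of Lemma 5.3. This gives a tame model $\mathcal K$ on all of $T$. All the collapsing maps are homotopic to the identity, so $Wp_*\mathcal K\cong W\iota_*\mathcal G$. Lemma 5.4 finishes the proof. ∎

**Remark 5.5 (sharpness of Theorem B in rank one).** Let $H_1,\dots,H_s\subset(\mathbb C^\times)^n$ be subtori of dimension $e\ge1$ with pairwise finite intersections. Then $\bigoplus\mathcal O_{H_i}$ is the mirror of a rank-one brane if and only if no three of their Lie algebras are linearly independent.

Necessity is Theorem B. Conversely, $\mathcal O_{H_i}$ is the mirror of the constant sheaf on a codimension-$e$ subtorus of $T$. Under the hypothesis, general translates of these subtori meet transversally and have no triple points. Along each component $C$ of a double locus, insert $k_C\boxtimes\mathcal H$. The resulting sheaf is elementary, so Lemmas 5.2 and 5.4 apply.

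## 6. Proofs of Theorem A and the Corollary

**Theorem A(1).** Put $d=n-e$. The Koszul complex of $d$ equations is a tensor product of $d$ two-term complexes, so Theorem 5.1 applies. Every irreducible subvariety of codimension $d$ is a component of a complete intersection of codimension $d$.

**Theorem A(2).** Let $V$ be very general. It is smooth and irreducible.

Fix $I\subset\{1,\dots,n\}$ with $|I|=e$. The closure of $V$ in $\mathbb C^n$ meets $\{z_i=0:i\in I\}$ transversally at a point whose other coordinates are nonzero. As $a\in V$ approaches that point, the translated tangent space $a^{-1}T_aV$ tends to $\mathbb C^I$.

Using two disjoint sets $I$, we see that $(a,b)\mapsto a/b$ is an immersion somewhere on $V\times V$. So $D=\overline{VV^{-1}}$ has dimension $2e<n$.

Suppose $V$ is a component of the support of a rank-one mirror. By Theorem C, some nonzero Laurent polynomial $\Phi$ with rational coefficients vanishes on $D$. Write $V_c$ for the complete intersection with coefficient vector $c$. The condition
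$$\Phi(a/b)=0\quad\text{for all }a,b\in V_c$$
is constructible over $\mathbb Q$ and holds for an algebraically independent $c$. So it holds on a dense open set of coefficients.

The variety $\{(c,a,b):a\ne b,\ a,b\in V_c\}$ is a vector bundle over the complement of the diagonal in $G\times G$. It is irreducible and dominates the coefficient space. Hence $\Phi(a/b)$ vanishes on all of it, which forces $\Phi=0$. This is a contradiction. ∎

**The Corollary.** Translate the curve $V$ so that $1\in V$, and let $V^{(j)}$ be the closure of its $j$-fold product. Theorem B gives $\dim V^{(r+2)}<r+2$. So $V^{(j)}=V^{(j+1)}$ for some $j\le r+1$. Then $V$ lies in the identity component of the stabilizer of $V^{(j)}$, a subtorus of dimension at most $j$.

Conversely, suppose $V$ lies in a translated 2-torus. Apply Theorem 5.1 with $n=2$ and $d=1$. Then take the product with the zero section of $T^*T^{n-2}$, carrying the appropriate rank-one local system. (For $n=1$, use a cotangent fibre.) ∎

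## 7. Tropical lifts

Write $T^*T=T\times\mathbb R^n$. Let $\operatorname{As}(L)\subset\mathbb R^n$ be the closed cone over the projection of $\partial_\infty L$. A *tropical fan* $\Sigma$ is a balanced rational fan of pure dimension $e\ge1$, with nonzero integer weights $w_\sigma$ on its maximal cones.

An **exact lift** of $\Sigma$ is a graded, embedded, exact, eventually conical Lagrangian $L$ with the following properties.

1. $\operatorname{As}(L)$ meets some linear subspace of codimension $e$ only in $0$. This holds whenever $\operatorname{As}(L)$ lies in a small enough conical neighbourhood of $\Sigma$.
2. The relative interior of each maximal cone $\sigma$ meets an open cone $U_\sigma$ over which $L$ is, at infinity, a disjoint union of conormals of translates of the subtorus $\sigma^\perp\subset T$. Their number, counted with the signs given by the grading, is $w_\sigma$.

In characteristic two, every graded $L$ carries a rank-one brane by (Q), so no spin hypothesis is needed. Fix such a brane. For a component $V$ of $S$, let $m_V$ be the alternating sum of the lengths of the modules $H^i(M)$ at the generic point of $V$.

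We use standard facts about tropicalization [MS]. The set $\operatorname{Trop}V$ is a rational fan of pure dimension $\dim V$, and tropicalization takes products in $G$ to Minkowski sums. Also, $(1,0,\dots,0)\in\operatorname{Trop}V$ exactly when the closure $\overline V\subset\mathbb A^1\times(k^\times)^{n-1}$ meets $\{z_1=0\}$.

**Lemma 7.1.** *We have $\dim S\le e$. Let $\xi\in\sigma\cap U_\sigma$ be a primitive integral vector, and choose coordinates in which $\xi=(1,0,\dots,0)$. Then the cycle*
$$\sum_{\dim V=e}m_V\,[\overline V]\cdot[z_1=0]$$
*is a combination of translates of one subtorus, with total coefficient $\pm w_\sigma$. The sign is independent of $\sigma$.*

*Proof.* At first let $\xi=dx_1$ be any primitive vector. Put
$$\overline M=\Gamma_c(\{x_1>0\};\pi^*\mathcal F)[n].$$
A finite triangulation adapted to $\mathcal F$ and $\{x_1=0\}$ shows that $\overline M$ is perfect over $k[z_1,z_2^{\pm1},\dots,z_n^{\pm1}]$. Inverting $z_1$ recovers $M$.

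The restriction of $\overline M$ to $z_1=0$ is $\Gamma_c(\{0<x_1\le1\};\pi^*\mathcal F)[n]$. Push forward along $x_1$ and subdivide $(0,1]$ into half-open intervals. This exhibits the restriction as a finite iterated extension of the complexes
$$\Gamma_c(\mathbb R^{n-1};\pi^*\Phi_c)[n],\qquad \Phi_c=(\Gamma_{\{x_1\ge c\}}\mathcal F)|_{x_1=c}.$$
The sheaf $\Phi_c$ is supported on the points $x$ with $(x,\xi)\in SS(\mathcal F)$.

If $\xi\notin\operatorname{As}(L)$, every $\Phi_c$ vanishes, so $\xi\notin\operatorname{Trop}S$. Thus $\operatorname{Trop}S\subset\operatorname{As}(L)$. The subspace in condition 1 may be taken rational. By the valuative criterion, the projection of $S$ to the corresponding $e$-dimensional quotient torus is proper, hence finite. So $\dim S\le e$.

Now let $\xi\in\sigma\cap U_\sigma$. Since $\mathcal F$ is simple, the $\Phi_c$ consist of one shifted rank-one local system on each torus of condition 2. Each contributes the structure sheaf of a translate of a fixed $(e-1)$-dimensional subtorus, shifted according to the grading.

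So the $(e-1)$-cycle of $\overline M|_{z_1=0}$ has total coefficient $\pm w_\sigma$. By [F, Lemma A.2.7], this cycle is the one in the statement. ∎

**Proof of Theorem D(1).** By Lemma 7.1, $\operatorname{Trop}S$ contains an open subset of each maximal cone $\sigma$. Hence some $e$-dimensional component $V_\sigma$ has tropicalization containing an open subset of $\sigma$. If $\sigma_1,\sigma_2,\sigma_3$ have independent spans, then $\dim V_{\sigma_1}V_{\sigma_2}V_{\sigma_3}=3e$. This contradicts Theorem B with $r=1$. ∎

**Lemma 7.2.** *Let $V_1,V_2$ be one-dimensional components of $S$, possibly equal, that are not translates of a common one-dimensional subtorus. Then at their generic points $M$ is concentrated in one and the same degree.*

*Proof.* The hypothesis implies $\dim V_1V_2^{-1}=2$. Choose general $a\in V_1$ and $b\in V_2$, and put $g=a/b$. Then $a$ is isolated in $S\cap gS$. At $a$ and $b$, the nonzero cohomology modules of $M$ are Cohen–Macaulay of dimension one. Let $s_j$ and $t_j$ be the lowest and highest degrees of $M$ generically along $V_j$.

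The lowest degree $i$ of the finite complex $N_{a,g}$ is its depth. By tensor–Hom adjunction,
$$i=\operatorname{depth}_bM-t_1=1+s_2-t_1.$$
By Lemma 4.1, a nonzero class in $H^i(N_{a,g})$ equals $W(u)$ for some $u\in H^i(L;k_g)$. So $i\ge0$.

Suppose $i=0$. On each component of $L$, the section $u$ is either zero or invertible. So $W(u)$ is an isomorphism from a nonzero direct summand $M'$ of $M$ onto $M'\otimes k_g$. Since $W(u)$ is supported at $a$, so is $M'$. This contradicts the Cohen–Macaulay property at $a$.

Hence $i\ge1$, that is, $t_1\le s_2$. By symmetry $t_2\le s_1$, so all four degrees are equal. ∎

**Proof of Theorem D(2).** Suppose $\Sigma$ has an exact lift. By part 1 it lies in a plane. If it is a line, its two weights are equal by balancing.

Otherwise, the one-dimensional components of $S$ are not all translates of one subtorus. Lemma 7.2 then shows that $M$ is generically concentrated in the same degree along all of them. So their multiplicities $m_V$ have the same sign. By Lemma 7.1, so do the weights.

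For the converse, a line is lifted by parallel conormal bundles. Otherwise we may assume the weights are positive, since shifting the grading reverses all signs. Then $\Sigma$ is the normal fan of a lattice polygon, weighted by edge lengths.

There is a consistent bipartite graph in $T^2$ with this Newton polygon [GK]. Its conjugate Lagrangian is embedded, exact and graded [STWZ]. By [TWZ], its boundary is Legendrian isotopic to the required union of lifts of geodesics, and a generic mirror is a line bundle on a curve with this Newton polygon.

Extend the Legendrian isotopy to $T^*T^2$. By Lemma 7.1, the signed counts are the edge lengths, up to an overall shift of grading. The product with the zero section of $T^*T^{n-2}$ is the required lift. ∎

## 8. The minimality conjecture

Kuo and Williams proved the following when $\mathcal F$ is concentrated in one degree, and conjectured it in general.

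**Proposition 8.1.** *If $\mathcal F$ is constructible and $W\mathcal F$ is an $R$-module $M$, then $\dim\operatorname{supp}\mathcal F\ge\operatorname{pd}M$.*

*Proof.* Let $q=\dim\operatorname{supp}\mathcal F$. Filter $\mathcal F$ by the skeleta of an adapted triangulation. This gives a filtration of $M$ with $q+1$ graded pieces, each a sum of shifts of $R$.

By the ghost lemma [C], any composite of $q+1$ maps starting at $M$ vanishes if each map is zero on cohomology. Apply this to the syzygy maps
$$M\to\Omega M[1]\to\dots\to\Omega^{q+1}M[q+1].$$
Their composite lies in $\operatorname{Ext}^{q+1}(M,\Omega^{q+1}M)=\operatorname{Ext}^1(\Omega^qM,\Omega^{q+1}M)$. It is the class of the presentation of $\Omega^qM$ as a quotient of a free module. That presentation therefore splits, so $\Omega^qM$ is projective and $\operatorname{pd}M\le q$. ∎

## References

* [AS] M. Abouzaid, I. Smith, *Exact Lagrangians in plumbings*, arXiv:1107.0129.
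* [C] J. D. Christensen, *Ideals in triangulated categories: phantoms, ghosts and skeleta*, Adv. Math. 136 (1998).
* [F] W. Fulton, *Intersection Theory*, Springer.
* [G] S. Guillermou, *Sheaves and symplectic geometry of cotangent bundles*, Astérisque 440 (2023).
* [GK] A. Goncharov, R. Kenyon, *Dimers and cluster integrable systems*, Ann. Sci. ÉNS 46 (2013).
* [GKS] S. Guillermou, M. Kashiwara, P. Schapira, *Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems*, Duke Math. J. 161 (2012).
* [GPS] S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024).
* [Ha] S. Haney, *Cusped hyperbolic Lagrangians as mirrors to lines in three-space*, arXiv:2402.03296.
* [Hi1] J. Hicks, *Tropical Lagrangian hypersurfaces are unobstructed*, J. Topol. 13 (2020).
* [Hi2] J. Hicks, *Realizability in tropical geometry and unobstructedness of Lagrangian submanifolds*, Geom. Topol. 29 (2025).
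* [Hir] M. Hirsch, *On imbedding differentiable manifolds in Euclidean space*, Ann. of Math. 73 (1961).
* [JT] X. Jin, D. Treumann, *Brane structures in microlocal sheaf theory*, arXiv:1704.04291.
* [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer.
* [KW] C. Kuo, H. Williams, *Tropical Lagrangian coamoebae and generalized dimer models*, arXiv:2412.18071.
* [Ma] D. Matessi, *Lagrangian pairs of pants*, arXiv:1802.02993; *Lagrangian submanifolds from tropical hypersurfaces*, arXiv:1804.01469.
* [Mi] G. Mikhalkin, *Examples of tropical-to-Lagrangian correspondence*, Eur. J. Math. 5 (2019).
* [MS] D. Maclagan, B. Sturmfels, *Introduction to Tropical Geometry*, AMS.
* [NZ] D. Nadler, E. Zaslow, *Constructible sheaves and the Fukaya category*, J. Amer. Math. Soc. 22 (2009).
* [P] C. Procesi, *The invariant theory of $n\times n$ matrices*, Adv. Math. 19 (1976).
* [Se] P. Seidel, *Exact Lagrangian submanifolds of $T^*S^n$ and the graded Kronecker quiver*, arXiv:math/0401212.
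* [SS] N. Sheridan, I. Smith, *Lagrangian cobordism and tropical curves*, arXiv:1805.07924.
* [STWZ] V. Shende, D. Treumann, H. Williams, E. Zaslow, *Cluster varieties from Legendrian knots*, Duke Math. J. 168 (2019).
* [TWZ] D. Treumann, H. Williams, E. Zaslow, *Kasteleyn operators from mirror symmetry*, arXiv:1810.05985.
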